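\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\act}{\mathcal{A}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title{Containment and closed curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a convex body in $\RR^n$ of minimal width $w$. It is shown that $K$ contains a translate of every closed curve of length $\sqrt{3}\,w$, and that the constant $\sqrt{3}$ is optimal for every $n \geq 2$. Equivalently, a closed billiard trajectory in $K$ is at least $\sqrt{3}/2$ times as long as the shortest trajectory with two bounces.

When length is measured by an arbitrary, possibly asymmetric, norm, the optimal factor $2/\sqrt{3}$ between these lengths is shown to become
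$$\frac{\pi}{2G}\ln n + O(1),$$
where $G$ is Catalan's constant. It follows that the Ekeland--Hofer--Zehnder capacity $c$ satisfies no dimension-free inequality of Rogers--Shephard type. The supremum of $c(X-X)/c(X)$ over convex bodies $X \subseteq \RR^{2n}$ has exact order $\ln n$.
\end{abstract}

\maketitle

How short must a closed curve be if, whatever its shape, it is to fit inside a given convex body $K$ after a translation? One obstruction can be read from the one-dimensional shadows of $K$. A segment traversed back and forth is a closed curve, so the length cannot exceed twice the minimal width. The problem treated here is to decide how far this obstruction is from being the only one.

Let us measure length by the support function of a second convex body $T$. The unit ball $T = B$ gives Euclidean length. Write $\xi_T(K)$ for the greatest length up to which all closed curves fit in $K$, and $\delta_T(K)$ for the greatest length up to which all doubled segments do. The first number is the length of a shortest closed billiard trajectory in $K$, and is also the symplectic capacity of $K \times T$ \cite{ABKS,AO,BB,BC}. The second depends only on the widths of $K$ and $T$. Evidently $\xi_T(K) \leq \delta_T(K)$, and we seek the best inequality in the other direction.

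Symmetry removes the difficulty: if $K$ and $T$ are both centrally symmetric, then $\xi_T(K) = \delta_T(K)$ \cite{AKO}. Our problem therefore asks how much the shortest trajectory can grow when the bodies are replaced by their difference bodies. Balitskiy \cite{Bal} studied comparisons of this kind, mostly in the plane, under the name of {\em Rogers--Shephard type inequalities}. In higher dimensions the estimates known to us are those given by classical inclusions. Jung's theorem yields $\xi_B(K) \geq \sqrt{2}\,w(K)$, where $w(K)$ is the minimal width. For general $T$, the fact that $K-K$ fits in $(n+1)K$ yields a factor that grows linearly with $n$.

In \cite{Klain} Klain uses Helly's theorem to show that containment in $\RR^n$ is decided by inscribed polytopes with $n+1$ vertices, and that containment of $d$-dimensional shadows is decided by those with $d+1$ vertices. He then separates the two kinds of containment by means of circumscribed simplices. We apply this scheme to closed curves. It reduces our problem to a pair of closed polygons with $n+1$ sides, one inscribed in the curve and the other formed from the normals of a circumscribed simplex. The results are as follows.
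\begin{enumerate}
\item[(1)] Every convex body $K \subseteq \RR^n$ satisfies
$$\xi_B(K) \geq \sqrt{3}\, w(K).$$
The constant is optimal for every $n \geq 2$. For even $n$ it is attained by the regular simplex. (Theorem~\ref{euclid})\\

\item[(2)] The supremum of $\delta_T(K)/\xi_T(K)$ over all convex bodies $K,T \subseteq \RR^n$ is a matrix constant $\gamma_{n+1}$, defined in Section~\ref{sec-log}, and
$$\gamma_{n+1} = \frac{\pi}{2G} \ln n + O(1),$$
where $G = 0.9159\ldots$ is Catalan's constant. (Theorem~\ref{general})\\

\item[(3)] Let $c$ denote the Ekeland--Hofer--Zehnder capacity. The supremum of $c(X-X)/c(X)$ over all convex bodies $X \subseteq \RR^{2n}$ has order $\ln n$. Over Lagrangian products it equals $4\gamma_{n+1}$. (Theorem~\ref{capacity})
\end{enumerate}
In particular, the Brunn--Minkowski inequality $c(X-X) \geq 4c(X)$ of Artstein-Avidan and Ostrover \cite{AO-BM} has no dimension-free converse. Moreover, the comparison of Gluskin and Ostrover \cite{GO} between capacity and linear symplectic shadows fails without central symmetry, by a factor of exact order $\ln n$ (Corollary~\ref{linear}).

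The planar case of (1) is not new; see \cite{Bal}. The use of Helly's theorem for closed curves goes back to Bezdek and Connelly \cite{BC} and to Bezdek and Bezdek \cite{BB}, and was extended to asymmetric norms in \cite{ABKS}. The logarithmic growth of triangular sums of matrices, which lies behind (2), is due to Kwapie\'n and Pe{\l}czy\'nski \cite{KP}. It appears for the cut norm in the work of Charikar, Makarychev and Makarychev \cite{CMM}. We give a separate proof, which determines the leading constant. Triangular sums were connected with capacities of polytopes by Haim-Kislev \cite{HK} and by Leipold and Vallentin \cite{LV}. For other aspects of the covering problem see Ghomi \cite{Ghomi} and Balitskiy, Mitrofanov and Polyanskii \cite{BMP}.

\section{Background}

A {\em convex body} is a compact convex set with non-empty interior. Its support function is $h_K(u) = \max_{x \in K} x \cdot u$, and its width function is
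$$w_K(u) = h_K(u) + h_K(-u) = h_{K-K}(u).$$
The minimal width $w(K)$ is the least value of $w_K$ on unit vectors. We say that a set $S$ {\em fits in} $K$ if some translate of $S$ lies in $K$. The orthogonal projection, or shadow, of $S$ on a subspace $E$ is written $S_E$.

\begin{theorem}[Klain \cite{Klain}]
Let $S \subseteq \RR^n$ be compact, let $K \subseteq \RR^n$ be a convex body, and let $1 \leq d \leq n$. These two conditions are equivalent:
\begin{enumerate}
\item[\bf (i)] Any $d+1$ points of $S$ fit in $K$.
\item[\bf (ii)] The shadow $S_E$ fits in $K_E$ whenever $\dim E = d$.
\end{enumerate}
\label{klain}
\end{theorem}
The theorem is stated in \cite{Klain} for convex $S$. The general case follows because {\bf (i)} passes from $S$ to its convex hull, as one sees by averaging translation vectors.

A {\em closed polygon} is a cyclic sequence of points $Q = (x_1, \ldots, x_m)$, with repetitions allowed. Its edges are $v_j = x_{j+1} - x_j$. If $T$ is a convex body, the {\em $T$-length} of $Q$ is
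$$\ell_T(Q) = h_T(v_1) + \cdots + h_T(v_m).$$
This is unchanged when $T$ is translated, and it does not increase when a vertex is deleted. The $T$-length of a closed curve is the supremum over inscribed polygons.

Call $Q$ {\em blocked} by $K$ if $Q$ does not fit in $\inte K$, and define
\begin{align*}
\xi_T(K) &= \inf\{ \ell_T(Q) \;|\; Q \hbox{ is blocked by } K\},\\
\delta_T(K) &= \inf\{ \ell_T(Q) \;|\; Q \hbox{ has two vertices and is blocked by } K\}.
\end{align*}
By Theorem~\ref{klain} and compactness, $\xi_T(K)$ is the greatest length up to which all closed curves fit in $K$. Likewise $\delta_T(K)$ is the greatest length up to which all their one-dimensional shadows fit in those of $K$. The number $\xi_T(K)$ is also the least $T$-length of a closed generalized billiard trajectory in $K$ \cite{ABKS,BB}. We will use only the definition above.

The polygon $(0,v)$ has length $w_T(v)$. It is blocked exactly when $v \notin \inte(K-K)$, that is, when $u \cdot v \geq w_K(u)$ for some $u \neq 0$. Hence $\delta_T(K)$ is the largest constant $\delta$ such that
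\begin{equation}
\delta \; u \cdot v \leq w_K(u)\, w_T(v) \qquad \hbox{for all } u,v \in \RR^n.
\label{delta}
\end{equation}
In particular $\delta_B(K) = 2w(K)$.

The next lemma is the form of the Helly argument that we need. It is standard; compare \cite{ABKS,BB,Klain,Lutwak}. Given vectors $u_1, \ldots, u_m$ and a set $I$ of indices, write $u_I = \sum_{i \in I} u_i$.

\begin{lemma}
A closed polygon $Q = (x_1, \ldots, x_m)$ is blocked by $K$ if and only if there are vectors $u_1, \ldots, u_m$, not all zero, such that $\sum_i u_i = 0$ and
\begin{equation}
L := \sum_i h_K(u_i) \leq \sum_i u_i \cdot x_i.
\label{cert}
\end{equation}
If $Q$ is blocked, then some $n+1$ or fewer of its vertices already form a blocked polygon.
\label{helly}
\end{lemma}

\begin{proof}
The polygon is blocked exactly when the open convex sets $\inte K - x_i$ have no common point. Helly's theorem gives the last assertion.

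If these sets have no common point, then their product misses the diagonal subspace of $(\RR^n)^m$. Some non-zero linear functional $(u_1, \ldots, u_m)$ therefore vanishes on the diagonal and is non-positive on the product. This gives $\sum_i u_i = 0$ and~(\ref{cert}).

Conversely, suppose that $x_i + t \in \inte K$ for all $i$. If the $u_i$ sum to zero and do not all vanish, then
$\sum_i u_i \cdot x_i = \sum_i u_i \cdot (x_i + t) < L$.
\end{proof}

Two remarks on~(\ref{cert}) will be used repeatedly. First, $-u_I$ is the sum of the $u_i$ with $i \notin I$, and similarly for the edges $v_j$. Subadditivity of support functions gives
\begin{equation}
w_K(u_I) \leq L \quad \hbox{ and } \quad w_T(v_J) \leq \ell_T(Q)
\label{subset}
\end{equation}
for all $I$ and $J$. In particular $L > 0$. Second, put $p_j = u_1 + \cdots + u_j$. Since the $u_i$ and the $v_j$ both sum to zero, every point $z$ satisfies
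\begin{equation}
\sum_i u_i \cdot x_i = \sum_{j < i} u_i \cdot v_j = \sum_j (z - p_j) \cdot v_j.
\label{abel}
\end{equation}

Our extremal examples come from simplices, described as follows.

\begin{lemma}
Let $m = n+1$, and suppose that $u_1, \ldots, u_m$ span $\RR^n$ and sum to zero. Then
$$\Delta = \{x \in \RR^n \;|\; u_i \cdot x \leq 1/m \hbox{ for all } i\}$$
is an $n$-simplex with $h_\Delta(u_i) = 1/m$, and for all real $\alpha_1, \ldots, \alpha_m$,
$$w_\Delta\Big(\sum_i \alpha_i u_i\Big) = \max_i \alpha_i - \min_i \alpha_i.$$
\label{simplex}
\end{lemma}

\begin{proof}
The map $x \mapsto (u_1 \cdot x, \ldots, u_m \cdot x)$ is an isomorphism onto the hyperplane of vectors with coordinate sum zero. Hence $\Delta$ is a simplex, whose $k$th vertex satisfies $u_i \cdot x = 1/m$ for $i \neq k$, and $u_k \cdot x = 1/m - 1$. At this vertex the functional $\sum_i \alpha_i u_i$ takes the value $\frac{1}{m}\sum_i \alpha_i - \alpha_k$.
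\end{proof}

\section{Euclidean curves and minimal width}

For Euclidean length the best constant does not depend on the dimension.

\begin{theorem}[Closed Curve Containment Theorem]
Let $K \subseteq \RR^n$ be a convex body. Then
$$\xi_B(K) \geq \sqrt{3}\, w(K),$$
so that every closed curve of length at most $\sqrt{3}\,w(K)$ fits in $K$. Equality is attained for every $n \geq 2$. When $n$ is even it is attained by the regular simplex.
\label{euclid}
\end{theorem}

The proof rests on a variant of Jung's theorem for closed polygons. If $M$ is as in the following lemma, Jung's theorem gives the radius $M/\sqrt{2}$, using only sums of consecutive edges. We also use sums over two separate runs of edges.

\begin{lemma}
Suppose that $u_1 + \cdots + u_m = 0$ and that $|u_I| \leq M$ for every $I$. Then the points $p_j = u_1 + \cdots + u_j$ lie in a ball of radius $M/\sqrt{3}$.
\label{jung}
\end{lemma}

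\begin{proof}
Let $z$ and $R$ be the center and radius of the smallest ball containing the $p_j$. Then $z = \sum_j \lambda_j p_j$, where the weights $\lambda_j \geq 0$ sum to one and vanish unless $|p_j - z| = R$.

Extend $u_j$ and $p_j$ periodically to all $j \in \ZZ$. Let $j: \RR \rightarrow \ZZ$ be a non-decreasing function with $j(s+1) = j(s) + m$ that takes each value $i \in \{1, \ldots, m\}$ on a (possibly empty) half-open interval of length $\lambda_i$. The function $p(s) = p_{j(s)} - z$ has period $1$, mean zero, and constant length $R$. Its autocorrelation
$$\rho(t) = \int_0^1 p(s) \cdot p(s+t)\, ds$$
is even, has period $1$, and has mean zero. In particular $\int_0^{1/2} \rho(t)\, dt = 0$.

If $s_1 \leq s_2 \leq s_3 \leq s_4 \leq s_1 + 1$, then the index ranges $j(s_1) < i \leq j(s_2)$ and $j(s_3) < i \leq j(s_4)$ are disjoint modulo $m$. The sum of the $u_i$ over these ranges has the form $u_I$, so that
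\begin{equation}
|p(s_2) - p(s_1) + p(s_4) - p(s_3)|^2 \leq M^2.
\label{four}
\end{equation}
Apply this to $(s,\, s,\, s,\, s + \frac12)$ and integrate over $s \in [0,1]$. We obtain
\begin{equation}
2R^2 - 2\rho(\tfrac12) \leq M^2.
\label{first}
\end{equation}
Next apply~(\ref{four}) to $(s-t,\, s,\, s+t,\, s+\frac12)$, where $0 \leq t \leq \frac12$. Integration over $s$ gives
$$4R^2 + 2\rho(\tfrac12) + 2\rho(2t) - 4\rho(t) - 4\rho(\tfrac12 - t) \leq M^2.$$
Each of the last three terms on the left has mean zero over $0 \leq t \leq \frac12$. Therefore
\begin{equation}
4R^2 + 2\rho(\tfrac12) \leq M^2.
\label{second}
\end{equation}
The sum of~(\ref{first}) and~(\ref{second}) is $6R^2 \leq 2M^2$.
\end{proof}

\begin{proof}[{\bf\em Proof of Theorem~\ref{euclid}}]
Let $Q$ be blocked by $K$, and let the $u_i$ and $L$ be given by Lemma~\ref{helly}. By~(\ref{subset}) we have $|u_I| \leq L/w(K)$ for every $I$. Lemma~\ref{jung} provides a point $z$ within distance $L/(\sqrt{3}\,w(K))$ of every $p_j$. It follows from~(\ref{cert}) and~(\ref{abel}) that
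$$L \leq \sum_j (z - p_j) \cdot v_j \leq \frac{L}{\sqrt{3}\,w(K)}\, \ell_B(Q).$$
Since $L > 0$, the inequality is proved.

Now let $n$ be even and $m = n+1$. Identify $\RR^n$ with the hyperplane of vectors in $\RR^m$ with coordinate sum zero, and let $u_i$ be the projection on it of the $i$th standard basis vector. The simplex $\Delta$ of Lemma~\ref{simplex} is then regular, and $|u_I|^2 = k(m-k)/m$ when $I$ has $k$ elements. By that lemma the vectors $u$ with $w_\Delta(u) \leq 1$ form the convex hull of the $u_I$. Since $m$ is odd,
$$w(\Delta)^{-2} = \max_I |u_I|^2 = \frac{m^2-1}{4m}.$$
By cyclic symmetry the points $p_j$ all have the same distance $R$ from their centroid $z$, and
$$R^2 = \frac{1}{2m^2} \sum_{i,j} |p_i - p_j|^2 = \frac{1}{2m}\sum_{k=0}^{m-1} \frac{k(m-k)}{m} = \frac{m^2-1}{12m}.$$
The vectors $v_j = (z - p_j)/(mR^2)$ are the edges of a closed polygon. By~(\ref{abel}) both sides of~(\ref{cert}) equal $1$, so this polygon is blocked by $\Delta$. Its length is $1/R = \sqrt{3}\,w(\Delta)$.

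For odd $n \geq 3$, take the product of a regular $(n-1)$-simplex with an orthogonal segment whose length is the minimal width of that simplex. The product has the same minimal width, and the same polygon is blocked.
\end{proof}

For other symmetric norms the constant changes, but remains bounded. The following observation is Bohnenblust's classical argument \cite{Bohn} in our setting, and is close to the bound $\xi_{K^\circ}(K) \geq 2 + 2/n$ of \cite{ABKS}. We include it for comparison with the next section.

\begin{proposition}
If $T = -T$, then $\delta_T(K) \leq \frac{2n}{n+1}\, \xi_T(K)$ for every convex body $K \subseteq \RR^n$. The constant is optimal.
\label{norms}
\end{proposition}

\begin{proof}
Let $Q$ be a blocked polygon with $n+1$ vertices, and let $\|\cdot\|$ be the norm with unit ball $T$. Write $\delta = \delta_T(K)$. By~(\ref{delta}) and~(\ref{subset}) we have $\|u_I\| \leq 2L/\delta$, so the $p_j$ have pairwise distances at most $2L/\delta$. Their centroid $z$ is within $\frac{n}{n+1} \cdot 2L/\delta$ of each of them, and the inequality follows from~(\ref{cert}) and~(\ref{abel}).

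If $K$ is a simplex and $T$ is the polar of $K-K$, then $\delta = 2$. The centroids of the facets of $K$ form a blocked polygon whose $n+1$ edges each have length $1/n$.
\end{proof}

\section{Long curves may be hidden without being covered}
\label{sec-log}

Once $T$ is allowed to be asymmetric, no constant works in all dimensions.

Call a real $m \times m$ matrix $a = (a_{ij})$ {\em balanced} if each of its rows and columns sums to zero. Define its triangular sum and its cut norm by
$$\tau(a) = \sum_{j < i} a_{ij} \quad \hbox{ and } \quad \|a\| = \max_{I,J} \Big| \sum_{i \in I} \sum_{j \in J} a_{ij} \Big|.$$
For $m \geq 2$, let $\gamma_m$ be the least number such that $\tau(a) \leq \gamma_m \|a\|$ for all balanced $m \times m$ matrices. Throughout the rest of this note,
$$G = \sum_{r=0}^\infty \frac{(-1)^r}{(2r+1)^2} \quad \hbox{ and } \quad \kappa = \frac{\pi}{2G} = 1.7149\ldots$$

\begin{theorem}[Generalized Closed Curve Containment Theorem] \hfill\\
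The supremum of $\delta_T(K)/\xi_T(K)$ over all convex bodies $K,T \subseteq \RR^n$ is $\gamma_{n+1}$. It is approached by pairs of simplices, and it satisfies
$$\kappa \ln \frac{e(n+1)}{2\pi} \leq \gamma_{n+1} \leq \kappa \ln \big(4(n+1)\big).$$
\label{general}
\end{theorem}

Four lemmas are needed. The first two translate the geometric problem into the matrix problem, and the last two estimate $\gamma_m$.

\begin{lemma}
If a closed polygon $Q$ with $m$ vertices is blocked by $K$, then $\delta_T(K) \leq \gamma_m\, \ell_T(Q)$.
\label{to-matrix}
\end{lemma}

\begin{proof}
Take the $u_i$ and $L$ from Lemma~\ref{helly}. The matrix $a_{ij} = u_i \cdot v_j$ is balanced, and $\tau(a) \geq L$ by~(\ref{cert}) and~(\ref{abel}). Its sum over $I \times J$ is $u_I \cdot v_J$. Hence~(\ref{delta}) and~(\ref{subset}) give $\delta_T(K)\|a\| \leq L\, \ell_T(Q)$, and
$$\delta_T(K)\, L \leq \delta_T(K)\, \gamma_m \|a\| \leq \gamma_m L\, \ell_T(Q).$$
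Now divide by $L$.
\end{proof}

\begin{lemma}
Let $m = n+1$, and let $a$ be a balanced $m \times m$ matrix of rank $n$ with $\tau(a) > 0$. Then there are simplices $K,T \subseteq \RR^n$ such that
$$\xi_T(K) \leq \frac{1}{\tau(a)} \quad \hbox{ and } \quad \delta_T(K) \geq \frac{1}{\|a\|}.$$
\label{from-matrix}
\end{lemma}

\begin{proof}
Choose $u_1, \ldots, u_m$ spanning $\RR^n$ and summing to zero. Since the columns of $a$ sum to zero, there are unique vectors $v_j$ with $u_i \cdot v_j = a_{ij}$. They sum to zero because the rows of $a$ do, and they span $\RR^n$ because $a$ has rank $n$. Let $K$ and $T$ be the simplices that Lemma~\ref{simplex} associates with the $u_i$ and the $v_j$, respectively.

The closed polygon with edges $v_j/\tau(a)$ has $T$-length $1/\tau(a)$. By~(\ref{abel}) it satisfies~(\ref{cert}) with both sides equal to $1$, so it is blocked by $K$.

Any two vectors can be written $u = \sum_i \alpha_i u_i$ and $v = \sum_j \beta_j v_j$, where $\min \alpha_i = \min \beta_j = 0$. Lemma~\ref{simplex} gives $w_K(u) = \max \alpha_i$ and $w_T(v) = \max \beta_j$. A bilinear form on a product of two cubes attains its maximum at a pair of vertices, so
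$$u \cdot v = \sum_{i,j} \alpha_i \beta_j a_{ij} \leq \|a\|\, w_K(u)\, w_T(v).$$
The bound on $\delta_T(K)$ follows from~(\ref{delta}).
\end{proof}

\begin{lemma}
We have $\gamma_m \leq \kappa \ln (4m)$.
\label{upper}
\end{lemma}

\begin{proof}
Let $\Lambda$ be the triangle wave determined by $\Lambda(t) = 4t$ for $|t| \leq \frac14$ and $\Lambda(t + \frac12) = -\Lambda(t)$. It is a correlation of square waves: if $q(t) = \sgn \sin 2\pi t$, then
\begin{equation}
\Lambda(s-t) = \int_0^1 q(s + \varphi)\, q(t + \varphi + \tfrac14)\, d\varphi.
\label{square}
\end{equation}
Its Fourier series is
$$\Lambda(t) = \frac{8}{\pi^2} \sum_{r=0}^\infty \frac{(-1)^r}{(2r+1)^2}\, \sin 2\pi(2r+1)t.$$
The integrals $\int_0^N \frac{\sin x}{x}\,dx$ are bounded and tend to $\pi/2$, so we may integrate term by term to obtain
\begin{equation}
\int_0^\infty \Lambda(k\theta)\, \frac{dk}{k} = \frac{4G}{\pi}\, \sgn \theta.
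\label{sign}
\end{equation}

Let $a$ be balanced. Put $\theta_{ij} = i - j - \frac12$, which is positive exactly when $j < i$, and put
$$f(k) = \sum_{i,j} a_{ij}\, \Lambda(k\theta_{ij}).$$
Since $\sum_{i,j} a_{ij} \sgn \theta_{ij} = 2\tau(a)$, formula~(\ref{sign}) yields
$$\tau(a) = \frac{\pi}{8G} \int_0^\infty f(k)\, \frac{dk}{k}.$$
The function $f$ has three properties.
\begin{enumerate}
\item[\bf (i)] $|f(k)| \leq 4\|a\|$. Indeed, if $\sigma$ and $\sigma'$ are sign vectors that are positive on $I$ and $J$, then $\sum_{i,j} a_{ij}\sigma_i\sigma'_j = 4\sum_{I \times J} a_{ij}$, because $a$ is balanced. By~(\ref{square}), $f(k)$ is an average of such sums.
\item[\bf (ii)] $f(k) = 0$ for $0 \leq k \leq 1/(4m)$. In this range $\Lambda(k\theta_{ij}) = 4k\theta_{ij}$ is a function of $i$ plus a function of $j$.
\item[\bf (iii)] $f(k+1) = -f(k)$, because $\theta_{ij} \in \ZZ + \frac12$.
\end{enumerate}
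For a positive integer $N$, properties {\bf (ii)} and {\bf (iii)} give
$$\int_0^N f(k)\, \frac{dk}{k} = \int_{1/(4m)}^1 f(k) \sum_{r=0}^{N-1} \frac{(-1)^r}{k+r}\; dk.$$
The alternating sum lies between $0$ and $1/k$. By {\bf (i)} the integral is at most $4\|a\| \ln(4m)$, and the lemma follows.
\end{proof}

The matching example comes from the conjugate function on the circle $\RR/\ZZ$,
$$Hg(s) = \hbox{p.v.} \int_0^1 g(t) \cot \pi(s-t)\, dt.$$
Recall that $H$ annihilates constants and that $Hg$ has mean zero for $g \in L^2$. We use a theorem of Stein and Weiss \cite{SW}: if $F \subseteq \RR/\ZZ$ has measure $\mu$, then for $y > 0$ the set on which $|H\one_F| > y$ has measure
\begin{equation}
\frac{2}{\pi} \arctan \frac{\sin \pi\mu}{\sinh \pi y}.
\label{sw}
\end{equation}

\begin{lemma}
We have $\gamma_m \geq \kappa \ln \frac{em}{2\pi}$.
\label{lower}
\end{lemma}

\begin{proof}
Divide the circle into the arcs $C_i = [\frac{i-1}{m}, \frac{i}{m})$, and define
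$$a_{ij} = \int_{C_i} H\one_{C_j}(s)\, ds.$$
This matrix is balanced. Its sum over $I \times J$ is $\int_E H\one_F$, where $E$ and $F$ are the corresponding unions of arcs. Since $H\one_F$ has mean zero, this is at most $\frac12 \int |H\one_F|$ in absolute value. The quantity~(\ref{sw}) is largest for $\mu = \frac12$, when it equals $\frac{4}{\pi}\arctan e^{-\pi y}$. Therefore
$$\|a\| \leq \frac{2}{\pi} \int_0^\infty \arctan e^{-\pi y}\, dy = \frac{2}{\pi^2} \int_0^1 \frac{\arctan t}{t}\, dt = \frac{2G}{\pi^2}.$$

For $0 \leq b < 1$, direct integration gives
$$\pi\, H\one_{[0,b)}(s) = \ln|2\sin \pi s| - \ln|2\sin \pi(s-b)|.$$
Take $b = (i-1)/m$, integrate over $C_i$, and sum over $i$. Since $\ln|2\sin\pi s|$ has mean zero on the circle,
$$\pi\,\tau(a) = -m \int_0^{1/m} \ln(2\sin \pi s)\, ds \geq -m\int_0^{1/m} \ln(2\pi s)\, ds = \ln\frac{em}{2\pi}.$$
Combine these two estimates with $\tau(a) \leq \gamma_m \|a\|$.
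\end{proof}

\begin{proof}[{\bf\em Proof of Theorem~\ref{general}}]
By Lemma~\ref{helly}, and by repeating vertices if necessary, the infimum that defines $\xi_T(K)$ may be taken over polygons with exactly $n+1$ vertices. Lemma~\ref{to-matrix} then gives $\delta_T(K) \leq \gamma_{n+1}\, \xi_T(K)$.

The balanced matrices of size $n+1$ are the bilinear forms on an $n$-dimensional space, so those of rank $n$ are dense among them. By Lemma~\ref{from-matrix} there are pairs of simplices for which $\delta_T(K)/\xi_T(K)$ is arbitrarily close to $\gamma_{n+1}$. Lemmas~\ref{upper} and~\ref{lower} supply the numerical bounds.
\end{proof}

Passing from widths to shadows of any fixed dimension does not restore a uniform constant.

\begin{corollary}
Let $1 \leq d < n$ and $0 < \lambda < \gamma_{n+1}/\gamma_{d+1}$. There are simplices $K,T \subseteq \RR^n$ with the following property. If $S$ is any closed curve of $T$-length at most $\lambda\, \xi_T(K)$, then $S_E$ fits in $K_E$ for every $d$-dimensional subspace $E$.
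\label{shadows}
\end{corollary}

\begin{proof}
Choose $K$ and $T$ so that $\lambda\,\xi_T(K) < \delta_T(K)/\gamma_{d+1}$. Any $d+1$ points of $S$, taken in cyclic order, form a polygon of length less than $\delta_T(K)/\gamma_{d+1}$. By Lemma~\ref{to-matrix} they fit in $K$, and Theorem~\ref{klain} applies.
\end{proof}

\section{Difference bodies and capacities}

We now express these results as inequalities of Rogers--Shephard type. Recall from \cite{AKO} that $\xi_T(K) = \delta_T(K)$ when $K$ and $T$ are centrally symmetric. Passing to a difference body doubles the width function, so~(\ref{delta}) gives
\begin{equation}
\xi_{T-T}(K-K) = 4\,\delta_T(K)
\label{both}
\end{equation}
for all convex bodies $K$ and $T$. In the same way $\xi_B(K-K) = 4w(K)$.

\begin{corollary}
Let $n \geq 2$.
\begin{enumerate}
\item[\bf (i)] The supremum of $\xi_B(K-K)/\xi_B(K)$ in $\RR^n$ is $4/\sqrt{3}$.
\item[\bf (ii)] The supremum of $\xi_T(K-K)/\xi_T(K)$ in $\RR^n$ lies between $\gamma_{n+1}$ and $2\gamma_{n+1}$, and so has order $\ln n$.
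\end{enumerate}
\label{rs}
\end{corollary}

\begin{proof}
Part {\bf (i)} restates Theorem~\ref{euclid}. If $\ell_T(Q) < \delta_T(K)$, then every pair of vertices of $Q$ fits in $\inte K$, so that $Q - x_1 \subseteq \inte(K-K)$. Hence
$$\delta_T(K) \leq \xi_T(K-K) \leq \delta_T(K-K) = 2\,\delta_T(K),$$
and {\bf (ii)} follows from Theorem~\ref{general}.
\end{proof}

Let $\omega$ be the standard symplectic form on $\RR^{2n} = \RR^n \times \RR^n$. The {\em action} of a closed polygon $Z$ with edges $u_1, \ldots, u_m$ is
$$\act(Z) = \frac12 \sum_{j < i} \omega(u_j, u_i),$$
which is the integral along $Z$ of a primitive of $\omega$. We need two known facts about the Ekeland--Hofer--Zehnder capacity $c(X)$ of a convex body $X \subseteq \RR^{2n}$. The first is Clarke's dual action principle (see \cite{AO-BM}), which may be written
\begin{equation}
\frac{1}{4c(X)} = \sup_Z \frac{\act(Z)}{\ell_X(Z)^2},
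\label{clarke}
\end{equation}
where $Z$ runs over non-constant closed polygons. The second \cite{ABKS,AO} concerns {\em Lagrangian products} of convex bodies $K, T \subseteq \RR^n$:
\begin{equation}
c(K \times T) = \xi_T(K).
\label{product}
\end{equation}
Both formulas extend from smooth, strictly convex bodies to all convex bodies by monotonicity and homogeneity.

\begin{theorem}
Every convex body $X \subseteq \RR^{2n}$ satisfies
$$c(X-X) \leq 32\kappa \ln(6n+3)\; c(X).$$
The order $\ln n$ is optimal. Indeed, the supremum of $c(X-X)/c(X)$ over Lagrangian products is
$$4\gamma_{n+1} = \frac{2\pi}{G} \ln n + O(1).$$
\label{capacity}
\end{theorem}

For general $X$ we no longer have Helly's theorem to limit the number of edges in~(\ref{clarke}). It is enough, however, to approximate by polygons whose number of edges is polynomial in $n$. Let $\delta(X)$ be the largest constant $\delta$ such that
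$$\delta\, \omega(u,v) \leq w_X(u)\, w_X(v) \qquad \hbox{for all } u,v \in \RR^{2n}.$$

\begin{lemma}
Every convex body $X \subseteq \RR^{2n}$ satisfies
$$c(X) \leq \delta(X) \leq 8\kappa \ln(6n+3)\; c(X).$$
\label{symp}
\end{lemma}

\begin{proof}
Write $c = c(X)$ and $\delta = \delta(X)$. The parallelogram with edges $u,v,-u,-v$ has action $\omega(u,v)$ and length $w_X(u) + w_X(v)$. Choose $u$ and $v$ with $w_X(u) = w_X(v) = 1$ and $\omega(u,v) = 1/\delta$. Then~(\ref{clarke}) gives $c \leq \delta$.

For the second inequality, place the centroid of $X$ at the origin. By Minkowski's inclusion $-X \subseteq 2nX$ we have $h_X(-u) \leq 2n\, h_X(u)$. Let $Z$ be a non-constant closed polygon, let $\ell = \ell_X(Z)$, and let $m = 2(2n+1)^2$. Divide $Z$ into $m$ arcs on each of which the $X$-length is $\ell/m$. The points of division form a polygon $Z'$ with $\ell_X(Z') \leq \ell$. Closing up the $k$th arc by its reversed chord gives a polygon $Z_k$ with $\ell_X(Z_k) \leq (2n+1)\ell/m$. Since action is a line integral,
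$$\act(Z) = \act(Z') + \sum_{k=1}^m \act(Z_k).$$

By~(\ref{clarke}),
$$\sum_{k=1}^m \act(Z_k) \leq m \cdot \frac{(2n+1)^2\ell^2}{4c\,m^2} = \frac{\ell^2}{8c}.$$
If $u_1, \ldots, u_m$ are the edges of $Z'$, then the matrix $a_{ij} = \omega(u_j,u_i)$ is balanced and $\tau(a) = 2\act(Z')$. As in~(\ref{subset}) we have $w_X(u_I) \leq \ell$ for every $I$, so that $\|a\| \leq \ell^2/\delta$. Therefore
$$\frac{\act(Z)}{\ell^2} \leq \frac{\gamma_m}{2\delta} + \frac{1}{8c}.$$
The supremum of the left side over $Z$ is $1/(4c)$. It follows that $\delta \leq 4\gamma_m c$. Finally, Lemma~\ref{upper} gives $\gamma_m \leq \kappa \ln\big(8(2n+1)^2\big) \leq 2\kappa\ln(6n+3)$.
\end{proof}

\begin{proof}[{\bf\em Proof of Theorem~\ref{capacity}}]
Lemma~\ref{symp}, applied first to $X-X$ and then to $X$, gives
$$c(X-X) \leq \delta(X-X) = 4\,\delta(X) \leq 32\kappa\ln(6n+3)\; c(X).$$
If $X = K \times T$, then $X-X = (K-K) \times (T-T)$. By~(\ref{both}) and~(\ref{product}),
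$$\frac{c(X-X)}{c(X)} = \frac{4\,\delta_T(K)}{\xi_T(K)},$$
and Theorem~\ref{general} completes the proof.
\end{proof}

The {\em linearized cylindrical capacity} $s(X)$ is the infimum of the areas of the shadows
$$\{(u \cdot x,\, v \cdot x) \;|\; x \in X\} \subseteq \RR^2, \qquad \hbox{where } \omega(u,v) = 1.$$
Gluskin and Ostrover \cite{GO} showed that $s(X)/c(X)$ is bounded by an absolute constant when $X$ is centrally symmetric. Their hypothesis cannot be removed.

\begin{corollary}
The supremum of $s(X)/c(X)$ over all convex bodies $X \subseteq \RR^{2n}$ lies between $\frac12\gamma_{n+1}$ and $8\kappa\ln(6n+3)$.
\label{linear}
\end{corollary}

\begin{proof}
Each of these shadows lies in a rectangle of area $w_X(u)w_X(v)$, so that $s(X) \leq \delta(X)$. The upper bound follows from Lemma~\ref{symp}.

A planar convex body lies in a rectangle of at most twice its area, namely the smallest one with a side parallel to a diameter. Rotating the plane of the shadow changes $u$ and $v$, but preserves $\omega(u,v)$. Hence $\delta(X) \leq 2s(X)$, and
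$$s(X) \geq \tfrac12\,\delta(X) = \tfrac18\,\delta(X-X) \geq \tfrac18\, c(X-X).$$
The lower bound now follows from Theorem~\ref{capacity}.
\end{proof}

\section{Concluding remarks}

Our extremal bodies are polytopes, but their corners play no essential role. The quantities $\xi_T(K)$ and $\delta_T(K)$ are monotone and homogeneous in each body, and hence continuous. All of the suprema above are therefore unchanged if only smooth, strictly convex bodies are admitted. Several finer questions remain open.

\begin{enumerate}
\item[I.] Which convex bodies satisfy $\xi_B(K) = \sqrt{3}\,w(K)$?
\end{enumerate}
Theorem~\ref{euclid} gives the regular simplices of even dimension. Their products with sufficiently wide bodies are further examples.

\begin{enumerate}
\item[II.] Suppose that, for every closed curve of Euclidean length $1$, each $d$-dimensional shadow fits in the corresponding shadow of $K$. What is the least $\lambda$, independent of $K$ and $n$, such that all of these curves fit in $\lambda K$?
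\end{enumerate}
For $d = 1$ the answer is $2/\sqrt{3}$, by Theorem~\ref{euclid}. Corollary~\ref{shadows} shows that no such constant exists for asymmetric lengths.

\begin{enumerate}
\item[III.] What are the leading constants in Corollary~\ref{rs}{\bf (ii)}, and in Theorem~\ref{capacity} for arbitrary convex bodies?
\end{enumerate}
We have determined the first only within a factor of $2$, and the second within a factor of $8$. It would be interesting to know whether Lagrangian products of simplices are asymptotically extremal in Theorem~\ref{capacity}.

\end{document}
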